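\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\Bach}{\mathrm{Bach}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Conformal regularity of the big bang and the Weyl curvature hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether a big bang at which the Ricci curvature dominates the conformal curvature can always be removed by a conformal rescaling. For smooth solutions of the Einstein--Euler equations with $p=w\rho$, $0<w<1$, we prove that it can. If the Weyl, Cotton and Bach tensors, measured in units of the density, stay below a threshold depending only on $w$, then the conformal metric extends smoothly to a spacelike boundary. The condition is also necessary, and no symmetry, foliation, decay rate or bound on higher derivatives is assumed. For closed universes with scale-invariant bounds on the derivatives of the curvature, the extension exists if and only if the ratio of Weyl to Ricci curvature tends to zero. As a consequence, we obtain the FLRW rigidity conjectured by Tod from curvature conditions alone, without assuming a conformal extension.
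\end{abstract}

\section{Introduction}

In this paper we compare two ways of saying that the universe began in a gravitationally ordered state. One is a condition on curvature, and the other asks for a conformal extension. Throughout, $(M^4,g)$ is a smooth spacetime solving the Einstein--Euler equations
\begin{align}\label{EE}
\Ric-\tfrac12Rg+\Lambda g=(\rho+p)\,u^\flat\otimes u^\flat+pg,\qquad p=w\rho,\quad 0<w<1,
\end{align}
where $\rho>0$, $w$ is constant, and $u$ is a future-directed unit timelike field. The cosmological constant $\Lambda$ is arbitrary in the radiation case $w=\frac13$, and is taken to be zero otherwise. Tensors are measured in the rest frame of the fluid, that is, with the Riemannian metric $g+2u^\flat\otimes u^\flat$. Thus $|\Ric|$ is comparable to $\rho$ when $\rho$ is large. We set
\begin{align}\label{scales}
q=\frac{1+3w}{2}\in\Big(\frac12,2\Big),\qquad \mu=\Big(\frac\rho3\Big)^{1/2},\qquad \ell=\mu^{-\frac1{1+q}},\qquad \tau=\ell^{\,q}=\frac1{\mu\ell}.
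\end{align}
In the flat Friedmann--Lema\^itre--Robertson--Walker (FLRW) solution with $\Lambda=0$, the functions $\mu$, $\ell$ and $\tau$ are the Hubble rate, the scale factor and a multiple of conformal time. In general they are just powers of the density.

The first formulation is the Weyl curvature hypothesis of Penrose \cite{Penrose}. It asks that the Weyl tensor $W$ remain finite, or vanish, at an initial singularity where the Ricci tensor diverges. In the weaker form considered by Goode and Wainwright \cite{GW}, the ratio of Weyl to Ricci curvature tends to zero.

The second formulation asks for an \emph{isotropic singularity}: a rescaled metric, such as $\ell^{-2}g$, extends regularly to a spacelike boundary. Almost all of the mathematical theory starts from this assumption. Goode and Wainwright \cite{GW} derived from it the asymptotics of the fluid and of the curvature. Tod \cite{Tod87} conjectured that a perfect fluid whose Weyl tensor vanishes at the singularity is FLRW. Within the class of isotropic singularities, this was proved by Newman and Claudel--Newman \cite{Newman,CN} for radiation, and by Anguige and Tod \cite{AT} for $0<w\le1$. They did so by solving a singular Cauchy problem whose datum is the metric of the boundary. The same assumption underlies conformal cyclic cosmology, see \cite{TodLectures}.

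Since $W$ is conformally invariant, an isotropic singularity has finite Weyl curvature in the rescaled metric. The converse is the difficult direction. Tod asks in \cite[Section 3.2]{TodLectures} how general isotropic singularities are, and whether there are other singularities with finite Weyl tensor. The best available answer is the theorem of L\"ubbe and Tod \cite{LT} (see also \cite{Luebbe}, and \cite{LTBianchi} for homogeneous fluids). It uses no field equations. It produces a local $C^k$ conformal extension from bounds on the tractor curvature, which consists of the Weyl and Cotton tensors, and on its derivatives up to order $k+1$. These bounds are imposed in frames propagated along a congruence of conformal geodesics. On the dynamical side, Lim, van Elst, Uggla and Wainwright \cite{LEUW} derived the expansions of an isotropic singularity for solutions whose Hubble-normalised variables converge to the flat FLRW state, under further assumptions on spatial derivatives.

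In these results, regularity on the comoving scale $\ell$ is part of the hypothesis. A comparison between Weyl and Ricci curvature only sees the Hubble scale $\mu^{-1}=\tau\ell$, which becomes infinitely smaller at the singularity. For example, the bound $|W|\le\eps\rho$ allows the Weyl tensor of $\ell^{-2}g$ to grow like $\tau^{-2}$. It also leaves room for waves of ever shorter comoving wavelength. We will show that the field equations exclude both.

The proof has two stages. In the first, we collect the normalised deviations from the flat FLRW state into a field $U$, which our hypotheses make small but do not force to decay. Towards the singularity, every wavelength grows relative to the Hubble scale. In a covariant energy estimate this gives the $k$-th spatial derivative a favourable term proportional to $k$, and it follows that spatial derivatives of $U$ are much smaller than $U$ in weighted $L^2$ norms. What remains is an ODE along the flow lines with a saddle point, whose bounded solutions decay like $\tau^2$. A Hubble-sized region has comoving volume about $\tau^3$, so passing from $L^2$ to $L^\infty$ costs about $\tau^{-3/2}$. Since $2>\frac32$, some pointwise decay survives. In the second stage, this decay is bootstrapped to smoothness up to $\tau=0$.

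Several of the tools are known. Symmetric hyperbolic forms of \eqref{EE} in the fluid frame are due to Friedrich \cite{Friedrich} and van Elst--Ellis \cite{vEE}. Our interpolation argument is a weighted form of those of Hamilton \cite{Hamilton} and Kuwert--Sch\"atzle \cite{KS}. The second stage combines interpolation with energy estimates whose loss does not depend on the order, as in the theory of stable big bang formation \cite{FRS}. In Riemannian geometry, decay of the Weyl and Cotton tensors was used to construct conformal compactifications by Herzlich \cite{Herzlich}.

\subsection{Main results}

Our first result is local near the past end of one flow line of $u$.

\begin{defn}
An open set $\mathcal O\subset M$ is a \emph{big bang region} if the maximal past-directed flow line from each of its points stays in $\mathcal O$, and $\rho\to\infty$ along it.

A flow line \emph{starts at an isotropic singularity} if an initial segment of it lies in a chart $(\tau,x)\in(0,\tau_1)\times\mathbb B$ with the following properties. The set $\mathbb B\subset\mathbb R^3$ is a ball, and $x$ is constant along the flow. The fields $\tilde g=\ell^{-2}g$ and $\tilde u=\ell u$ extend smoothly to $[0,\tau_1)\times\mathbb B$. The extension of $\tilde g$ is Lorentzian, and $\tilde u$ is the unit normal of $\{\tau=0\}$.
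\end{defn}

We write $C$ for the Cotton tensor, $\Bach$ for the Bach tensor, and $h=g+u^\flat\otimes u^\flat$.

\begin{theorem}\label{ThmA}
There is $\eps_0=\eps_0(w)>0$ such that, for every solution of \eqref{EE} and every flow line $\gamma$, the following are equivalent.
\begin{enumerate}
\item[(i)] An initial segment of $\gamma$ lies in a big bang region on which
\begin{align}\label{Hcurv}
|W|\le\eps_0\rho,\qquad |C|\le\eps_0\rho^{3/2},\qquad|\Bach(u,u)|\le\eps_0\rho^2.
\end{align}
\item[(ii)] An initial segment of $\gamma$ lies in a big bang region on which
\begin{align}\label{Hkin}
|W|\le\eps_0\rho,\qquad|\nabla u^\flat-\mu h|\le\eps_0\rho^{1/2}.
\end{align}
\item[(iii)] $\gamma$ starts at an isotropic singularity.
\end{enumerate}
In this case the fluid is irrotational on all flow lines near $\gamma$, and near their past ends \eqref{Hcurv} and \eqref{Hkin} hold with $O(\tau^2)$ in place of $\eps_0$.
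\end{theorem}

Compared with \cite{LT}, condition (i) involves only two derivatives of $W$, it does not require the curvature of $\tilde g$ to be bounded, and it yields a $C^\infty$ extension. It says nothing a priori about the expansion of the fluid or the causal character of the singularity. Condition (ii) says that shear, vorticity and acceleration are small compared with the Hubble rate, and that the density parameter is close to one. The implication (ii)$\Rightarrow$(iii) is therefore a converse to the asymptotics of \cite{GW}, with no assumption on the derivatives of these quantities.

The restriction $w<1$ is necessary. The metrics $-dt^2+\sum t^{2p_i}dx_i^2$ with $\sum p_i=1$ and $\sum p_i^2<1$ solve the stiff fluid equations, $w=1$, with $\rho=(1-\sum p_i^2)/2t^2$. For $p_i$ close to $\frac13$ and not all equal, the ratios in \eqref{Hcurv} are arbitrarily small constants, and $|W|/\rho$ does not tend to zero.

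For closed universes the extension is global. Under scale-invariant derivative bounds of any size, the Weyl tensor alone decides whether it exists.

\begin{theorem}\label{ThmB}
Let $(M,g)$ be a globally hyperbolic solution of \eqref{EE} with a compact smooth spacelike Cauchy surface $S$. Assume that $\{\rho\le r\}\cap J^-(S)$ is compact for every $r$. Then the following are equivalent.
\begin{enumerate}
\item[(a)] \eqref{Hcurv} holds on $J^-(S)$ outside a compact set.
\item[(b)] On $J^-(S)$ we have $|W|/|\Ric|\to0$ as $\rho\to\infty$, and $\rho^{-3/2}|\nabla\Ric|+\rho^{-5/2}|\nabla^3W|$ is bounded.
\item[(c)] For some $\tau_1>0$, the function $\tau$ and the projection along the flow identify $\{\tau<\tau_1\}\cap J^-(S)$ with $(0,\tau_1)\times S$. The Lorentzian metric $\ell^{-2}g$ and the field $\ell u$ extend smoothly to $[0,\tau_1)\times S$, with $\ell u$ the timelike unit normal of the boundary.
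\end{enumerate}
\end{theorem}

Finally, we remove the assumption of a conformal extension from the rigidity theorem of \cite{Newman,CN,AT}.

\begin{theorem}\label{ThmC}
In the setting of Theorem \ref{ThmB}, assume (a) or (b). Suppose that $W$ is bounded on $J^-(S)$ or, more generally, that
\begin{align}\label{Hrigid}
|W|=o\big(\rho^{\frac{2}{3(1+w)}}\big)
\end{align}
at the past end of each flow line. Then $W\equiv0$ and $(M,g)$ is locally FLRW.
\end{theorem}

The solutions constructed in \cite{AT} show that $o$ cannot be replaced by $O$ in \eqref{Hrigid}. We do not treat dust or kinetic matter. Nor do we decide whether a bound on $W$ suffices when nothing at all is known about the derivatives of the curvature.

Section \ref{SecPrel} fixes the conventions and records the structure of the equations. Section \ref{SecDecay} turns smallness into decay. Section \ref{SecExt} constructs the extension and proves Theorem \ref{ThmA}, and Section \ref{SecClosed} proves Theorems \ref{ThmB} and \ref{ThmC}.

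\section{Preliminaries}\label{SecPrel}

\subsection{Geometric conventions}

The signature is $(-,+,+,+)$, and $\Ric_{bd}=g^{ac}\Riem_{abcd}$. The Schouten, Cotton and Bach tensors are
\[
\mathsf P=\tfrac12\big(\Ric-\tfrac R6g\big),\qquad C_{abc}=\nabla_a\mathsf P_{bc}-\nabla_b\mathsf P_{ac},\qquad\Bach_{bc}=\nabla^aC_{abc}+\mathsf P^{ad}W_{abdc}.
\]
By the Bianchi identity, $C$ is a divergence of $W$.

A tensor is \emph{spatial} if all its contractions with $u$ vanish. The indices $i,j,l$ refer to an oriented orthonormal frame of $u^\perp$ and are summed when repeated. The index $0$ means contraction with $u$. Let $\bar\nabla$ be the metric connection induced by $\nabla$ on $u^\perp$ and its tensor powers. On functions and spatial tensors we use the dimensionless derivatives
\[
L=\mu^{-1}\bar\nabla_u,\qquad D_i=\mu^{-1}\bar\nabla_i .
\]
The distribution $u^\perp$ is not assumed to be integrable.

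Define $N$ by $\nabla_iu_j=\mu(\delta_{ij}+N_{ij})$, and write $N=\vartheta h+\Sigma+\Omega$, with $\Sigma$ symmetric and trace-free and $\Omega$ skew. Let $\mu^2E_{ij}=W_{i0j0}$ and $\mu^2B_{ij}$ be the electric and magnetic parts of $W$. Put
\[
Z=D\log\ell,\qquad\lambda=|\Lambda/3|^{1/2}\mu^{-1},\qquad U=(N,Z,E,B,\lambda),
\]
\[
|U|^2=|N|^2+9w|Z|^2+|E|^2+|B|^2+\lambda^2 .
\]

We write $T_1*T_2$ for a constant linear combination of contractions of $T_1\otimes T_2$ with $h$ and the spatial volume form, and $1*T$ for such an expression that is linear in $T$. The symbol $Q$ stands for a term $U*U$, and $P(U)$ for a term $1*U+U*U$. Constants $c$ depend only on $w$. Constants $K$ may also depend on the solution and on the flow line under consideration.

\subsection{The normalised field equations}

The Euler equations read
\begin{align}\label{Euler}
L\log\ell=1+\vartheta,\qquad\nabla_uu=3w\mu Z,
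\end{align}
and we recall that $\log\mu=-(1+q)\log\ell$ and $3w=2q-1$. For spatial vector fields $X,Y$,
\[
[u,X]=\bar\nabla_uX-\nabla_Xu+g(\nabla_uu,X)u,\qquad[X,Y]=\bar\nabla_XY-\bar\nabla_YX+2\mu\,\Omega(X,Y)u .
\]
It follows that, for a function $f$,
\begin{align}\label{commscalar}
[L,D_i]f=q(1+\vartheta)D_if-(\Sigma+\Omega)_{ij}D_jf+(q-2)Z_iLf,
\end{align}
and that
\begin{align}\label{curlZ}
D_iZ_j-D_jZ_i=2(1+\vartheta)\Omega_{ij}.
\end{align}
By the Gauss equation, the curvature of $\bar\nabla$ is the projected curvature of $g$ plus a quadratic expression in $\nabla u$. It has the form $\mu^2P(U)$. Indeed, the only terms without a factor of $U$ occur on spatial planes, where they contribute $\mu^2-\mu^2=0$. Hence, for a spatial tensor $T$,
\begin{align}\label{comm}
\begin{split}
[L,D]T&=q\,DT+U*DT+U*LT+P(U)*T,\\
[D_i,D_j]T&=U*DT+U*LT+P(U)*T.
\end{split}
\end{align}

The Ricci identity for $u$ and the Bianchi identities give the standard $1+3$ covariant equations \cite[Section 2]{EvE}. In our variables, the evolution equations are
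\begin{subequations}\label{evol}
\begin{align}
LN_{ij}&=3wD_iZ_j+(q-1)N_{ij}+(1+q)\vartheta\delta_{ij}-E_{ij}+Q,\label{evolN}\\
LZ&=D\vartheta+2(q-1)Z+Q,\label{evolZ}\\
LE&=\curl B+(2q-1)E-(1+q)\Sigma+Q,\label{evolE}\\
LB&=-\curl E+(2q-1)B+Q,\label{evolB}\\
L\lambda&=2q\lambda+Q.\label{evoll}
\end{align}
\end{subequations}
Here $\curl$ is the symmetrised curl formed with $D$. Equation \eqref{evolZ} is \eqref{commscalar} for $f=\log\ell$. Equation \eqref{evoll} holds because $L\lambda=(1+q)(1+\vartheta)\lambda$, and either $q=1$ or $\lambda=0$. The constraints are
\begin{subequations}\label{constr}
\begin{align}
D_jN_{ij}&=3D_i\vartheta-2(1+q)Z_i+Q,\label{conN}\\
D_jE_{ij}&=-2(1+q)Z_i+Q,\label{conE}\\
D_jB_{ij}&=\pm(1+q)\epsilon_{ijl}\Omega_{jl}+Q,\label{conOm}\\
B&=1*D\Sigma+1*D\Omega+Q,\label{conB}
\end{align}
\end{subequations}
where the sign in \eqref{conOm} will not matter. We also need the trace and the skew part of \eqref{evolN} in more detail. The trace is the Raychaudhuri equation
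\begin{align}\label{Ray}
L\vartheta=q(2\vartheta+\vartheta^2)+wD_iZ_i+w(q-2)|Z|^2+\tfrac13\big(|\Omega|^2-|\Sigma|^2\big)+\operatorname{sgn}(\Lambda)\lambda^2 .
\end{align}
By \eqref{curlZ}, the skew part is the transport equation for the vorticity,
\begin{align}\label{vort}
L\Omega=(3q-2)\Omega+U*\Omega .
\end{align}

We will use these equations in two forms, one adapted to short wavelengths and one to long wavelengths. For the second, split $U$ into
\[
U^+=(\vartheta,\ \Sigma-E,\ \lambda),\qquad U^-=\big((1+q)\Sigma+E,\ Z,\ \Omega,\ B\big).
\]
The map $U\mapsto(U^+,U^-)$ is a linear isomorphism with constant coefficients.

\begin{lem}\label{LemStructure}
There are $\bar\nabla$-parallel symmetric endomorphisms $A^i$, with $|A^i\xi_i|\le|\xi|$ for all $\xi$, such that
\begin{align}\label{sym}
LU=A^iD_iU+P(U).
\end{align}
Let $P_1$ be the linear part of this $P$. For every $k\ge0$,
\begin{align}\label{symk}
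LD^kU=A^iD_iD^kU+(kq+P_1)D^kU+R_k,
\end{align}
where $R_k$ is a sum of terms $D^{j_1}U*\dots*D^{j_r}U$ with $r\ge2$ and $j_1+\dots+j_r\le k$. Moreover,
\begin{align}\label{saddle}
LU^+=2q\,U^++1*DU+Q,\qquad LU^-=-(2-q)U^-+1*DU+Q.
\end{align}
\end{lem}

\begin{proof}
By \eqref{curlZ} and \eqref{conN}, the first two evolution equations can be written as
\[
LN_{ij}=3wD_jZ_i+P(U),\qquad LZ_i=\tfrac13D_jN_{ij}+P(U).
\]
This block is symmetric for the norm $|N|^2+9w|Z|^2$, and its speeds are $0$ and $\pm\sqrt w$. The block of $(E,B)$ is symmetric because the symbol of $\curl$ is skew, and its speeds are at most one in absolute value. This proves \eqref{sym}.

Equation \eqref{symk} follows by induction on $k$. Apply $D$, use \eqref{comm}, and substitute \eqref{symk} in the terms $U*LD^kU$. The only new linear term is $qD^{k+1}U$. All the other new terms have at least two factors and at most $k+1$ derivatives.

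For \eqref{saddle}, we work modulo terms $1*DU+Q$. Then $L\vartheta=2q\vartheta$, $L\lambda=2q\lambda$, and
\[
L\Sigma=(q-1)\Sigma-E,\qquad LE=-(1+q)\Sigma+(2q-1)E.
\]
Thus $\Sigma-E$ and $(1+q)\Sigma+E$ have the eigenvalues $2q$ and $q-2$. By \eqref{conE}--\eqref{conB}, the fields $Z,\Omega,B$ are themselves of the form $1*DU+Q$. By \eqref{evol}, so are their $L$-derivatives. Hence they satisfy the second equation in \eqref{saddle}.
\end{proof}

The next lemma relates the conformal curvature to the fluid. It is important that $\vartheta$, on which \eqref{Hcurv} gives no direct information, does not appear in it.

\begin{lem}\label{LemCotton}
Every solution of \eqref{EE} satisfies
\[
|Z|+|\Sigma|+|\Omega|\le c\,\mu^{-3}|C|,\qquad|D_iZ_i|\le c\,\mu^{-4}|\Bach(u,u)|+c\,\mu^{-6}|C|^2 .
\]
\end{lem}

\begin{proof}
By \eqref{EE}, $\mathsf P=\mu^2\big((1+q)u^\flat\otimes u^\flat+\frac12g\big)+\frac\Lambda6g$. Differentiating and using \eqref{Euler},
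\[
C_{0ij}=(1+q)\mu^3(\Sigma+\Omega)_{ij},\qquad C_{i00}=-2(1+q)\mu^3Z_i,
\]
which gives the first bound. The form of $\mathsf P$ also shows that $\mathsf P^{ad}W_{a0d0}=0$. Therefore
\[
\Bach(u,u)=\nabla^a\big(C_{abc}u^bu^c\big)-C_{abc}\nabla^a(u^bu^c).
\]
The first term is $\mu^4\big(-2(1+q)D_iZ_i+Z*Z\big)$. In the second, the part $\mu(1+\vartheta)h$ of $\nabla u$ drops out, because $h^{ab}C_{abc}=0$ and $C_{0ii}=0$. The rest of $\nabla u$ is bounded by $c\mu(|Z|+|\Sigma|+|\Omega|)$.
\end{proof}

\section{Decay towards the singularity}\label{SecDecay}

In this section we assume (i) or (ii) of Theorem \ref{ThmA}, and we prove that $U$ and $DU$ decay like a power of $\tau$. We begin by finding a tube of flow lines on which $U$ is small.

\begin{lem}\label{LemTube}
For every small $\eps>0$ there is $\eps_0=\eps_0(w,\eps)>0$ such that (i) or (ii) implies the following. An initial segment of $\gamma$ is the line $x=0$ in a chart
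\[
\mathcal T=\{0<\tau\le\tau_1,\ |x|\le4\},\qquad\tau_1\le1,\qquad Lx=0,
\]
on which $U$ and the matrix $e_i^\alpha=D_ix^\alpha$ satisfy
\begin{align}\label{tube}
|U|\le\eps,\qquad|e|\le\eps\,\tau^{1/2},\qquad|e^{-1}|\le K\tau^{-11/10}.
\end{align}
\end{lem}

\begin{proof}
Since $\rho\to\infty$, we have $\lambda<\eps_0$ on an initial segment of $\gamma$. In case (ii), all the other components of $U$ are bounded by $c\eps_0$. In case (i), Lemma \ref{LemCotton} gives this bound for all of them except $\vartheta$, and also for $D_iZ_i$.

To control $\vartheta$ in case (i), put $y=1+\vartheta$ and parametrise the flow lines towards the past by $s$, with $d/ds=-L$. Where $\lambda<\eps_0$, equation \eqref{Ray} gives
\[
\Big|\frac{dy}{ds}-q(1-y^2)\Big|\le q\eta,\qquad\eta=c\eps_0<\tfrac12 .
\]
Hence $dy/ds\le-q\eta$ if $y\ge1+\eta$, and $dy/ds\ge q\eta/2$ if $0\le y\le1-\eta$. In particular $y$ is bounded above along $\gamma$. Since $d\log\ell/ds=-y$ and $\ell\to0$, we have $\int y\,ds\to+\infty$. So $s$ is unbounded, and $y$ is positive somewhere. It follows that $y$ enters $(1-\eta,1+\eta)$ and stays there.

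Since $\lambda$ is non-increasing towards the past when $y>0$, in both cases we obtain an open set which meets $\gamma$, is invariant under the past flow, and on which $|U|\le c\eps_0\le\eps$. There $L\tau=q(1+\vartheta)\tau>0$, and $\tau\to0$ along every flow line. Take a small closed ball around $\gamma$ in a level set of $\tau$, identify it with $\{|x|\le4\}$, and transport $x$ along the flow. This gives the chart.

By \eqref{commscalar}, $|\tau\partial_\tau e-e|\le c\eps|e|$, and the same holds for $e\xi$, with $\xi$ any constant covector. For small $\eps$ this gives $|e|\le K\tau^{9/10}$ and $|e^{-1}|\le K\tau^{-11/10}$. Decreasing $\tau_1$, we obtain \eqref{tube}.
\end{proof}

On functions, in this chart,
\begin{align}\label{coordLD}
L=q(1+\vartheta)\tau\partial_\tau,\qquad D_i=e_i^\alpha\partial_\alpha+qZ_i\,\tau\partial_\tau .
\end{align}
We integrate with the measure $d\nu=\mu\ell^{-3}dV_g$. By \eqref{Euler}, for spatial $Y$,
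\begin{align}\label{div}
\dv_\nu(\mu^{-1}u)=0,\qquad\dv_\nu(\mu^{-1}Y)=D_iY_i-3(1-w)Z_iY_i .
\end{align}
The first identity says that $d\nu=m(x)\big(q(1+\vartheta)\tau\big)^{-1}d\tau\,dx$ for a smooth function $m>0$. Thus $d\nu$ is comparable to $\tau^{-1}d\tau\,dx$.

The following lemma is the central estimate of the paper.

\begin{lem}\label{LemWeighted}
If $\eps$ is small enough, depending only on $w$, then \eqref{tube} implies
\[
\int_{\mathcal T\cap\{|x|\le1\}}\tau^{-18/5}\big(|U|+|DU|+|D^2U|\big)^6\,\frac{d\tau\,dx}{\tau}<\infty .
\]
\end{lem}

\begin{proof}
We first choose a weight and a cut-off. Let $\delta=(2-q)/10\in(0,\frac3{20})$. For $0<\sigma<1$ put
\[
\Theta=\tau^\delta\big(\tau^{1/2}+(|x|-1)_++\sigma\big)^{-15/2}.
\]
By \eqref{tube} and \eqref{coordLD}, for small $\eps$,
\begin{align}\label{weight}
-\tfrac{19}5q\le L\log\Theta\le2-q,\qquad|D\log\Theta|\le c\eps .
\end{align}
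Choose $\tau_0<\tau_1/2$, depending on $\sigma$, so small that $\Theta\le1$ for $\tau\le2\tau_0$. Let $\psi$ be smooth and non-decreasing, with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$. Put
\[
\chi=\psi(\tau/\tau_0)\,\psi\big(4-|x|+\tau^{1/2}\big).
\]
Then $\chi$ vanishes for $\tau\le\tau_0$ and for $|x|=4$, and it equals one on $\mathcal C=\{2\tau_0\le\tau\le\tau_1,\ |x|\le2\}$. Each of the two arguments $f$ of $\psi$ satisfies $|Df|\le c\eps\,Lf$. Hence
\begin{align}\label{cutoff}
|D\chi|\le L\chi,\qquad|D\chi|\le c\eps .
\end{align}

Let $k\ge6$ be an integer depending only on $w$, to be fixed in Claim \ref{ClaimTop}. Put $F_j=\chi^j|D^jU|$ for $j\ge1$, and $F_0=1_{\{\chi>0\}}|U|$. The norms $\|\cdot\|_p$ are taken with respect to $\Theta\,d\nu$, and $I_j=\|F_j\|_2^2$. All these are finite, because $\chi$ has compact support.

The computations below produce finitely many remainders of three kinds: boundary terms on $\tau=\tau_1$; the integral of $\Theta|U|^2$ over $\tau=2\tau_0$; and the part of $I_0$ outside $\mathcal C$. They are bounded independently of $\sigma$ and $\tau_0$. For the last kind, use that $\Theta\le1$ on $\{\tau_0\le\tau\le2\tau_0\}$ and $\Theta\le\tau^\delta$ on $\{|x|\ge2\}$. Let $K_0\geq1$ be a common bound for the remainders, and set
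\[
\mathcal S=\eps^{-1}K_0+\sum_{j=0}^kI_j .
\]
In this proof, $o(1)$ denotes a quantity bounded by $c\eps^a$, with $c,a>0$ depending only on $w$. Thus $K_0=o(1)\mathcal S$. We will show that every $I_j$ is $o(1)\mathcal S$ as well.

For $1\le j<J\le k$ and $p\in\{2,2J/j\}$, integrate by parts the outermost derivative of one factor $D^jU$ in $\int\chi^{jp}|D^jU|^p\,\Theta\,d\nu$. By \eqref{div}, \eqref{weight} and \eqref{cutoff},
\begin{align}\label{ibp}
\|F_j\|_p^p\le c\int F_{j-1}F_j^{p-2}\big(F_{j+1}+\eps F_j\big)\,\Theta\,d\nu+K_0 .
\end{align}

\begin{claim}\label{ClaimInterp}
For $1\le j<J\le k$ we have $\|F_j\|_{2J/j}^{2J/j}=o(1)\mathcal S$. Consequently $\|\chi^kR_k\|_2^2=o(1)\mathcal S$.
\end{claim}

\begin{proof}
Fix $J$. Put $a_j=\|F_j\|_{2J/j}^{2J/j}$ and $\mathcal S'=\max(\mathcal S,a_1,\dots,a_{J-1})$, and note that $a_J=I_J\le\mathcal S$. Since $2\le\frac{2J}{j+1}\le\frac{2J}j$, we have
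\[
\int F_j^{2J/(j+1)}\,\Theta\,d\nu\le I_j+a_j\le2\mathcal S'.
\]
Take $p=2J/j$ in \eqref{ibp}, and use H\"older's inequality with the exponents $\frac{2J}{j-1}$, $\frac p{p-2}$ and $\frac{2J}{j+1}$. This gives
\[
a_j\le c\,\|F_{j-1}\|_{2J/(j-1)}\,(\mathcal S')^{1-\frac{j-1}{2J}}+K_0 .
\]
Since $\|F_0\|_\infty\le\eps$, induction on $j$ gives $a_j=o(1)\mathcal S'$ for all $j<J$. For small $\eps$ this forces $\mathcal S'=\mathcal S$, and the first assertion follows.

Each term of $\chi^kR_k$ is bounded by $cF_{j_1}\cdots F_{j_r}$, with $r\ge2$ and $J=\sum j_i\le k$. If $J=0$, its squared norm is at most $c\eps^2I_0$. If $J\ge1$, its norm is at most $c\prod_i\|F_{j_i}\|_{2J/j_i}$. Each factor is at most $\mathcal S^{j_i/2J}$. At least one factor has $j_i<J$, and it contributes a further $o(1)$.
\end{proof}

\begin{claim}\label{ClaimTop}
If $k$ is large, depending only on $w$, then $I_j=o(1)\mathcal S$ for $1\le j\le k$.
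\end{claim}

\begin{proof}
Write $T=D^kU$ and $\Xi=\Theta\chi^{2k}$. By \eqref{symk},
\[
L|T|^2=D_i\langle A^iT,T\rangle+2kq|T|^2+2\langle P_1T+R_k,T\rangle .
\]
Multiply by $\Xi$ and integrate by parts using \eqref{div}. Since $|A^i\xi_i|\le|\xi|$,
\[
2kq\,I_k+\int\big(L\Xi-|D\Xi|\big)|T|^2d\nu\le\big(2|P_1|+1\big)I_k+2I_k^{1/2}\|\chi^kR_k\|_2+K_0 .
\]
By \eqref{cutoff}, the terms in which $\chi$ is differentiated are non-negative. So \eqref{weight} gives $L\Xi-|D\Xi|\ge-4q\,\Xi$. The endomorphism $P_1$ does not act on the derivative indices, and hence its norm does not depend on $k$. We fix $k\ge6$ such that
\[
2kq\ge4q+2|P_1|+2 .
\]
Claim \ref{ClaimInterp} then gives $I_k=o(1)\mathcal S$. For $1\le j<k$, the case $p=2$ of \eqref{ibp} gives
\[
I_j\le c\,\mathcal S^{1/2}I_{j+1}^{1/2}+c\eps\mathcal S+K_0,
\]
and the claim follows by descending induction.
\end{proof}

\begin{claim}\label{ClaimLow}
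We have $I_0\le cI_1+cK_0$.
\end{claim}

\begin{proof}
By \eqref{saddle} and \eqref{weight},
\begin{align*}
L\Big(\Theta\big(|U^+|^2-|U^-|^2\big)\Big)&\ge\Theta\Big(\tfrac q5|U^+|^2+(2-q)|U^-|^2-c|U||DU|-c|U|^3\Big)\\
&\ge\Theta\big(c^{-1}|U|^2-c|DU|^2\big).
\end{align*}
The second line uses $q<2$ and the smallness of $\eps$. Integrate over $\mathcal C$, where $\chi=1$. The vector field $L$ preserves $\nu$ and is tangent to $\{|x|=2\}$. So the left side leaves only boundary terms on $\tau=\tau_1$ and $\tau=2\tau_0$. These, and the part of $I_0$ outside $\mathcal C$, are bounded by $cK_0$.
\end{proof}

Claims \ref{ClaimTop} and \ref{ClaimLow} give $\sum_jI_j=o(1)\mathcal S$. For small $\eps$ we conclude that $\mathcal S\le2K_0/\eps$, uniformly in $\sigma$ and $\tau_0$. Claim \ref{ClaimInterp} with $(j,J)=(1,3)$ and $(2,6)$, together with $F_0^6\le F_0^2$, now bounds $\|F_0+F_1+F_2\|_6$ uniformly. On $\{|x|\le1\}$, the weight $\Theta$ tends to $\tau^{\delta-15/4}\ge\tau^{-18/5}$ as $\sigma\to0$. Letting $\sigma,\tau_0\to0$ and applying Fatou's lemma finishes the proof.
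\end{proof}

We now fix $\eps$ as in Lemma \ref{LemWeighted}, and then $\eps_0$ as in Lemma \ref{LemTube}. The main result of this section follows because $\frac{18}5$ exceeds the exponent of the comoving volume of a Hubble-sized region.

\begin{prop}\label{PropDecay}
On $\mathcal T\cap\{|x|\le\frac12\}$ we have $|U|+|DU|\le K\tau^\beta$, with $\beta=\frac1{20}$.
\end{prop}

\begin{proof}
Put $f=|U|+|DU|$. By \eqref{symk} with $k=0,1$, almost everywhere
\[
f+|Lf|+|Df|\le c\big(|U|+|DU|+|D^2U|\big).
\]
For $t\le\tau_1$ and $|x_0|\le\frac12$, consider the cylinder $\{t/2\le\tau\le t,\ |x-x_0|\le\frac12t^{11/10}\}$. On it, by \eqref{tube} and \eqref{coordLD}, the fields $t\partial_\tau$ and $t^{11/10}\partial_\alpha$ are combinations of $L$ and the $D_i$ with coefficients bounded by $K$. Rescale the cylinder to unit size. By Lemma \ref{LemWeighted}, the rescaled function satisfies
\[
\|f\|_{W^{1,6}}^6\le Kt^{\frac{18}5-\frac{33}{10}}=Kt^{\frac3{10}} .
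\]
In four dimensions $W^{1,6}$ embeds in $L^\infty$, and the result follows.
\end{proof}

\section{Conformal extension -- improved regularity}\label{SecExt}

We now pass from decay on the Hubble scale to smoothness in the comoving coordinates. Choose an orthonormal spatial frame $f_i$ on $\{\tau=\tau_1\}$, extend it by $Lf_i=0$, and put $\Gamma_{ijl}=g(D_if_j,f_l)$. From now on, tensors are identified with their components in this frame. Thus
\begin{align}\label{DUcoord}
LU=q(1+\vartheta)\tau\partial_\tau U,\qquad D_iU=e_i^\alpha\partial_\alpha U+qZ_i\,\tau\partial_\tau U+\Gamma*U.
\end{align}
Equation \eqref{sym}, together with \eqref{commscalar} applied to $x^\alpha$ and \eqref{comm} applied to $f_j$, gives
\begin{subequations}\label{coordsys}
\begin{align}
q\big(1+\vartheta-Z_iA^i\big)\tau\partial_\tau U&=e_i^\alpha A^i\partial_\alpha U+\Gamma*U+P(U),\label{sysU}\\
\tau\partial_\tau e&=e+G(U)e,\label{syse}\\
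\tau\partial_\tau\Gamma&=\Gamma+G(U)\Gamma+G(U).\label{sysG}
\end{align}
\end{subequations}
Here $G$ stands for various smooth functions on $\{|U|\le\eps\}$ which vanish at $0$. We write $f=O_\infty(\tau^a)$ if $f$ and each of its $x$-derivatives are $O(\tau^a)$ on $\{|x|\le\frac14\}$.

\begin{lem}\label{LemAllDer}
There is $b>0$ such that $U$ and $\Gamma$ are $O_\infty(\tau^b)$. Moreover $e/\tau=O_\infty(1)$, and the inverse of $e/\tau$ is bounded.
\end{lem}

\begin{proof}
We work on $\{|x|\le\frac12\}$. By Proposition \ref{PropDecay}, $G(U)$ is integrable with respect to $d\tau/\tau$. Apply Gr\"onwall's inequality to the equations for $e/\tau$ and $\Gamma/\tau$, starting from $\tau_1$. It shows that $e/\tau$ and its inverse are bounded, and that $|\Gamma|\le K\tau^\beta$. Then \eqref{sym} and \eqref{DUcoord} give
\[
|\tau\partial_\tau U|\le K\tau^\beta,\qquad|\partial_xU|\le K\tau^{\beta-1}.
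\]
Differentiating \eqref{syse} and \eqref{sysG} in $x$ and integrating in the same way, we get $|\partial_xe|\le K\tau^\beta$ and $|\partial_x\Gamma|\le K\tau^{\beta-1}$.

Put $\kappa=1-\beta/2$ and $\Phi=(U,\Gamma,\tau^{-\kappa}e)$. These bounds imply
\begin{align}\label{PhiSmall}
|\Phi|+|\tau\partial_\tau\Phi|+\tau^\kappa|\partial_x\Phi|\le K\tau^{\beta/2}.
\end{align}
The system \eqref{coordsys} takes the form
\[
\mathcal A^0(\Phi)\,\tau\partial_\tau\Phi=\tau^\kappa\mathcal A^\alpha(\Phi)\partial_\alpha\Phi+\mathcal F(\Phi).
\]
Its coefficients are smooth, the matrices are symmetric, and $\mathcal A^0(0)=\mathrm{Id}$, $\mathcal A^\alpha(0)=0$, $\mathcal F(0)=0$. For small $\tau$, define
\[
\mathcal E_n(\tau)=\sum_{|I|\le n}\int_{|x|<\frac14+\tau^\kappa}\big\langle\mathcal A^0\partial_x^I\Phi,\partial_x^I\Phi\big\rangle\,dx .
\]
Multiply the system by $(\mathcal A^0)^{-1}$, apply $\partial_x^I$, and pair with $\mathcal A^0\partial_x^I\Phi$. The Moser inequalities \cite[Chapter 13, Section 3]{Taylor} hold uniformly on these balls. For $|I|\le n$ they give
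\begin{align*}
\big\|[\partial_x^I,(\mathcal A^0)^{-1}\mathcal A^\alpha]\partial_\alpha\Phi\big\|_{L^2}&\le K_n\|\partial_x\Phi\|_{L^\infty}\|\Phi\|_{H^n},\\
\big\|(\mathcal A^0)^{-1}\mathcal F(\Phi)-\mathcal F'(0)\Phi\big\|_{H^n}&\le K_n\|\Phi\|_{L^\infty}\|\Phi\|_{H^n}.
\end{align*}
If $\mathbf n$ is the Euclidean normal of the ball, the boundary term in $\tau\mathcal E_n'$ has the matrix $\tau^\kappa(\kappa\mathcal A^0+\mathcal A^\alpha\mathbf n_\alpha)$. This is positive for small $\tau$. Using \eqref{PhiSmall}, we obtain
\[
-\tau\mathcal E_n'\le\big(2m_0+K_n\tau^{\beta/2}\big)\mathcal E_n,\qquad m_0=|\mathcal F'(0)| .
\]
Hence $\mathcal E_n\le K_n\tau^{-2m_0}$, where $m_0$ does not depend on $n$. By Sobolev embedding and interpolation on $\{|x|\le\frac14\}$,
\[
\|\Phi\|_{C^j}\le K_n\|\Phi\|_{C^0}^{1-j/n}\|\Phi\|_{C^n}^{j/n}\le K_n\,\tau^{\frac\beta2(1-\frac jn)-m_0\frac jn}.
\]
Taking $n$ large for each $j$ gives $\Phi=O_\infty(\tau^{\beta/4})$. Every $x$-derivative of $G(U)$ is therefore integrable with respect to $d\tau/\tau$, and \eqref{syse} gives $e/\tau=O_\infty(1)$.
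\end{proof}

With all spatial derivatives under control, the saddle structure \eqref{saddle} determines the exact rate and the regularity in time.

\begin{lem}\label{LemSmooth}
The functions $\tau^{-2}U$, $\tau^{-1}\Gamma$ and $\tau^{-1}e$ extend smoothly to $\{0\le\tau\le\tau_1,\ |x|\le\frac14\}$.
\end{lem}

\begin{proof}
Decreasing $b$, we may assume that $b<1$ and that $2/b$ is not an integer. Suppose that $U=O_\infty(\tau^a)$, where $a<2$ is a positive integer multiple of $b$. Then $\tau\partial_\tau U=O_\infty(\tau^a)$ by \eqref{sysU}. By \eqref{DUcoord} and Lemma \ref{LemAllDer}, both $DU$ and $U*U$ are $O_\infty(\tau^{a+b})$. So \eqref{saddle} gives
\[
\tau\partial_\tau U^+-2U^+=O_\infty(\tau^{a+b}),\qquad\tau\partial_\tau U^-+\tfrac{2-q}qU^-=O_\infty(\tau^{a+b}).
\]
Integrate the first equation from $\tau_1$. Integrate the second from $0$, where $\tau^{(2-q)/q}U^-$ vanishes. The result is $U=O_\infty(\tau^{\min(a+b,2)})$. After finitely many steps $U=O_\infty(\tau^2)$, and then \eqref{sysG} gives $\Gamma=O_\infty(\tau)$.

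Put $\Psi=(\tau^{-2}U^+,\tau^{-2}U^-,\tau^{-1}\Gamma,\tau^{-1}e)$, so that $\Psi=O_\infty(1)$. By \eqref{sysU} and \eqref{DUcoord}, $\tau^{-3}DU$ is a smooth function of $(\tau,\Psi,\partial_x\Psi)$, including at $\tau=0$. By \eqref{saddle}, \eqref{syse} and \eqref{sysG}, each component $f$ of $\Psi$ therefore satisfies
\[
\tau\partial_\tau f+a_ff=\tau\,\mathcal G(\tau,\Psi,\partial_x\Psi),\qquad a_f\in\{0,\ 1+2/q\},
\]
with $\mathcal G$ smooth. Regard $\mathcal G$ as a function of $(\tau,x)$. Since $f$ is bounded,
\[
\partial_\tau f(\tau,x)=\mathcal G(\tau,x)-a_f\int_0^1s^{a_f}\,\mathcal G(s\tau,x)\,ds .
\]
If $\partial_\tau^j\Psi=O_\infty(1)$ for all $j\le n$, the same holds for $\mathcal G$, and this formula gives $\partial_\tau^{n+1}\Psi=O_\infty(1)$. Thus all derivatives of $\Psi$ are bounded, and $\Psi$ extends smoothly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Assume (i) or (ii). Since $\mu\ell=\tau^{-1}$, formula \eqref{coordLD} shows that $\tilde g=\ell^{-2}g$ has the orthonormal frame
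\[
\ell u=q(1+\vartheta)\partial_\tau,\qquad\ell f_i=\tau^{-1}e_i^\alpha\partial_\alpha+qZ_i\partial_\tau .
\]
By Lemma \ref{LemSmooth}, these vector fields extend smoothly to $\tau=0$, where $\vartheta$ and $Z$ vanish. They remain independent there, by Lemma \ref{LemAllDer}. Hence $\tilde g$ extends as a smooth Lorentzian metric. The fields $\ell f_i$ are tangent to $\{\tau=0\}$, so $\ell u$ is its unit normal. This proves (iii). Also $U=O(\tau^2)$, which gives \eqref{Hkin} with $O(\tau^2)$ in place of $\eps_0$, and in particular (ii).

Consider a flow line in this chart on which $\Omega$ does not vanish identically. By \eqref{vort} and $U=O(\tau^2)$, we have $|\Omega|\ge K^{-1}\tau^{3-2/q}$ along it. Since $3-2/q<2$, this contradicts $\Omega=O(\tau^2)$. So the fluid is irrotational.

Conversely, assume (iii), and shrink the ball slightly. The chart is a big bang region. The $(1,3)$ Weyl tensors of $g$ and $\tilde g$ agree. Their Cotton tensors differ by a contraction of this tensor with $d\log\ell=d\tau/(q\tau)$, and $\Bach_g=\ell^{-2}\Bach_{\tilde g}$. Therefore
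\[
|W|=O(\ell^{-2}),\qquad|C|=O(\ell^{-3}\tau^{-1}),\qquad|\Bach|=O(\ell^{-4}).
\]
Since $\ell^{-1}=\tau\mu$, this is \eqref{Hcurv} with $O(\tau^2)$ in place of $\eps_0$. Decreasing $\tau_1$ gives (i).
\end{proof}

\section{Closed universes and FLRW rigidity}\label{SecClosed}

The time function and the conformal factor in Theorem \ref{ThmA} are determined by the density. The local extensions therefore fit together without any further choice.

\begin{proof}[Proof of Theorem \ref{ThmB}]
(a)$\Rightarrow$(c). Every flow line is an inextendible timelike curve. So it meets $S$ exactly once and leaves every compact set towards the past, and hence $\rho\to\infty$ along it. Let $\mathcal K$ be the compact set in (a). Then $I^-(S)\setminus J^+(\mathcal K)$ is a big bang region on which \eqref{Hcurv} holds. It contains an initial segment of every flow line, because $J^+(\mathcal K)\cap J^-(S)$ is compact.

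Apply Theorem \ref{ThmA} to each flow line. Finitely many of the resulting charts contain initial segments of all of them. Their transition maps have the form $(\tau,x)\mapsto(\tau,x'(x))$, so for small $\tau_1$ they combine into $(0,\tau_1)\times S$. The rest of $J^-(S)$ consists of the flow segments between two compact hypersurfaces, and is compact. Decreasing $\tau_1$ gives (c).

(c)$\Rightarrow$(b). The connections of $g$ and $\tilde g$ differ by $\tau^{-1}$ times a smooth tensor. Hence
\[
|\nabla^j\Riem|=O\big((\ell\tau)^{-2-j}\big)=O\big(\rho^{1+j/2}\big)
\]
for every $j$. Moreover $|W|=O(\tau^2\rho)$, as we have seen.

(b)$\Rightarrow$(a). By \eqref{EE}, the $00$ and $0i$ components of $\nabla_a\Ric$ are $\frac12(1+3w)\nabla_a\rho$ and $-(1+w)\rho\nabla_au_i$. So (b) gives
\begin{align}\label{typeI}
|\nabla u|+|\nabla\log\rho|\le K\rho^{1/2}.
\end{align}
Let $z\in J^-(S)$ be a point where $\rho(z)$ is large. Let $v\in T_zM$ satisfy $|v|=\rho(z)^{-1/2}$, and consider the geodesic $t\mapsto\exp_z(tv)$. By \eqref{typeI} and a continuity argument, there is $t_0>0$, independent of $z$ and $v$, with the following property. For $|t|\le t_0$, the density and the norms of parallel vectors change at most by a factor of two. In particular, the geodesic stays in a compact subset of $I^-(S)$ with bounded velocity, and so it exists for $|t|\le t_0$.

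Let $F(t)$ be a component of $W/\rho(z)$ in a parallel frame which is orthonormal and adapted to $u$ at $z$. By (b), $|F'''|\le K$, and $F\to0$ uniformly as $\rho(z)\to\infty$. By interpolation on $[-t_0,t_0]$, also $F'(0)\to0$ and $F''(0)\to0$ uniformly. Thus $|\nabla W|=o(\rho^{3/2})$, and the symmetric part of $\nabla^2W$ is $o(\rho^2)$. The skew part is a contraction of $\Riem\otimes W$, which is $o(\rho^2)$ too. Since $C$ and $\Bach(u,u)$ are contractions of $\nabla W$ and $\nabla^2W$, condition (a) follows.
\end{proof}

Once the extension is known, rigidity is a uniqueness statement of the kind proved in \cite{Newman,CN,AT}. The equations of Section \ref{SecPrel} give a short direct argument.

\begin{proof}[Proof of Theorem \ref{ThmC}]
By Theorems \ref{ThmA} and \ref{ThmB} and by \eqref{vort}, $\Omega=0$ on $M$. Put $V=(\Sigma,Z,E,B)$. Take the trace-free symmetric part of \eqref{evolN}, and use \eqref{conN} to replace $D_i\vartheta$ in \eqref{evolZ} by $\frac12D_j\Sigma_{ij}+(1+q)Z_i+Q$. No nonzero vector or trace-free symmetric tensor can be formed from the scalars $\vartheta$ and $\lambda$ alone. So every term $Q$ in these equations, in \eqref{evolE}, \eqref{evolB}, and in \eqref{constr} contains a factor of $V$. We obtain a linear homogeneous system
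\begin{align}\label{Vsys}
LV=\hat A^iD_iV+1*V+U*V .
\end{align}
It is symmetric for the norm $|\Sigma|^2+6w|Z|^2+|E|^2+|B|^2$. The speeds of the $(\Sigma,Z)$ block are $0$, $\pm\sqrt w$ and $\pm\sqrt{3w/4}$, so no speed exceeds one.

We claim that $V$ vanishes to infinite order at $\tau=0$. By Lemma \ref{LemSmooth}, $V=\tau^nV_n(x)+O_\infty(\tau^{n+1})$ with $n=2$. Suppose that this holds for some $n\ge2$. Then $DV$ and $U*V$ are $O(\tau^{n+1})$. The constraints \eqref{conE} and \eqref{conB} give $Z_n=0$ and $B_n=0$. The evolution equations for $\Sigma$ and $E$ give
\[
(nq+2-q)\big((1+q)\Sigma_n+E_n\big)=0,\qquad q(n-2)(\Sigma_n-E_n)=0 .
\]
If $n>2$, it follows that $V_n=0$. Assumption \eqref{Hrigid} says that $|W|=o(\ell^{-2})$, that is, $E=o(\tau^2)$. So $E_2=0$, and the first equation gives $V_2=0$ as well. The claim follows by induction.

In the coordinates $(\tau,x)$, the system \eqref{Vsys} divided by $\tau$ is symmetric hyperbolic. Its principal coefficients are smooth up to $\tau=0$, and its zeroth order coefficient is $O(\tau^{-1})$. Let $\mathcal E(\tau)$ be its $L^2$ energy on the sections of a cone $\{|x|<\frac14-K\tau\}$, with $K$ larger than all the coordinate speeds. Then $\mathcal E'\le K'\tau^{-1}\mathcal E$ for some constant $K'$. So $\tau^{-K'}\mathcal E$ is non-increasing, and by the claim it tends to zero at $\tau=0$. Hence $\mathcal E=0$.

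By compactness of $S$, $V$ vanishes on $J^-(S)$ outside a compact set, and therefore on some spacelike Cauchy surface. Uniqueness for the linear symmetric hyperbolic system \eqref{Vsys}, whose speeds are causal, gives $V=0$ on $M$. In particular $W\equiv0$.

The flow is now geodesic, irrotational and shear-free, and $D\ell=0$. Thus locally $g=-dt^2+\ell(t)^2g_0$, with $g_0$ independent of $t$. By the Gauss equation and $E=0$, the three-dimensional metric $g_0$ is Einstein, and so it has constant curvature.
\end{proof}

\end{document}
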